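\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{A note on the higher cohomology of commutative $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct in ZFC a separable scattered compact space $K$ such that the bounded Hochschild cohomology group $H^n(C(K),C(K))$ is nonzero for every $n\geq3$. The example comes from an almost disjoint family with an inseparable labelling. We also prove that these groups vanish for every metrizable $K$ and that, nevertheless, $C[0,1]$ has infinite global dimension.
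\end{abstract}

\maketitle

\section*{Background}

The Hochschild cohomology $H^n(A,M)$ of a Banach algebra $A$ with coefficients in a Banach bimodule $M$ is computed from the bounded multilinear maps $\varphi:A^n\to M$ and the differential
\begin{align*}
d\varphi(a_1,\dots,a_{n+1})={}&a_1\varphi(a_2,\dots,a_{n+1})+\sum_{i=1}^n(-1)^i\varphi(a_1,\dots,a_ia_{i+1},\dots,a_{n+1})\\
&+(-1)^{n+1}\varphi(a_1,\dots,a_n)a_{n+1}.
\end{align*}
One of the first results of the subject, proved by Kamowitz in 1962, says that $H^1(C(K),M)=H^2(C(K),M)=0$ whenever $K$ is compact Hausdorff and $M$ is symmetric, that is, its left and right actions agree (see \cite{kamowitz}, and \cite{johnson} for an extension to commutative amenable algebras).

It is an old question whether this continues in degrees $n\geq3$, above all for $M=C(K)$. By amenability it does when $M$ is a dual module, so in particular $H^n(C(K),C(K))=0$ when $C(K)$ is a von Neumann algebra. The vanishing of $H^n(A,A)$ for all von Neumann algebras, which is the Kadison-Ringrose conjecture (see \cite{sinclair-smith}), has recently been announced in \cite{openai}. For commutative $C^*$-algebras the question has, to our knowledge, remained open, even for $K=[0,1]$.

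We show in Theorem \ref{main} that the answer is negative in every degree $n\geq3$. The idea comes from Bice and Koszmider's treatment \cite{bice-koszmider} of the Akemann-Doner construction \cite{akemann-doner}. They label the members of an almost disjoint family by projections in a finite dimensional algebra. A commutative lifting would recover the labels asymptotically, and this is ruled out in ZFC by the inseparability of a Luzin family \cite{luzin}. Our labels are copies of $\C^2$ in finite dimensional commutative algebras, and the role of the lifting is played by a primitive of a cocycle. The use of almost disjoint families to obstruct linear liftings goes back at least to \cite{johnson-lindenstrauss}.

The example is not metrizable, and Theorem \ref{metrizable} shows that it cannot be. For metrizable $K$, including $[0,1]$, we prove that $H^n(C(K),C(K))=0$ for all $n\geq1$. The proof adds a parameter to Helemskii's proof that ideals with paracompact spectrum are projective (see \cite{helemskii}).

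For other coefficients metrizability does not help. Theorem \ref{symmetric} gives, for each uncountable compact metric $K$ and each $n\geq3$, a separable symmetric $M$ with $H^n(C(K),M)\neq0$. The same method determines the global dimension of $C(K)$. This is the supremum of the $n$ for which $\operatorname{Ext}^n(E,F)=H^n(C(K),\mathcal B(E,F))$ is nonzero for some left Banach modules $E$ and $F$. Helemskii proved that it is at least $2$ for infinite $K$, and Moran \cite{moran} found non-metrizable $K$ for which it is infinite (see \cite{helemskii} and \cite{problems} for this circle of problems). For $[0,1]$ we know of no earlier improvement on Helemskii's bound. Theorem \ref{global} shows that the global dimension is infinite for every uncountable compact metric space. These last three theorems do not use almost disjoint families.

Unlike a Luzin family, our family has cardinality $2^{\aleph_0}$. A primitive need not act coordinatewise, so we need a stronger form of inseparability than the one in \cite{bice-koszmider}. Some change is necessary: under Martin's axiom and the negation of the continuum hypothesis, every operator into $\ell_\infty/c_0$ from the algebra of an almost disjoint family of size $\aleph_1$ lifts to $\ell_\infty$ (see \cite{correa-tausk}), which would make our $3$-cocycle a coboundary.

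\section{Inseparable Families}

An almost disjoint family consists of infinite subsets of a countable set with pairwise finite intersections. We give $\wp(\N)$ the topology of $2^\N$.

\begin{definition}
Let $\LL\subseteq\wp(\N)$ be an almost disjoint family. A labelling $(\lambda_D)_{D\in\LL}$ by elements of a set $\Lambda$ is inseparable if the following holds. Whenever $\Lambda'\subseteq\Lambda$ is finite and, for each $\lambda\in\Lambda'$, $\mathcal F_\lambda\subseteq\wp(\N)$ is an $F_\sigma$ set containing all but countably many $D\in\LL$ with $\lambda_D=\lambda$, some infinite subset of $\N$ belongs to $\bigcap_{\lambda\in\Lambda'}\mathcal F_\lambda$.
\end{definition}

For $B\subseteq\N$, the sets $\{D:D\setminus B\text{ is finite}\}$ and $\{D:D\cap B\text{ is finite}\}$ are $F_\sigma$ and have no infinite member in common. So no $B$ separates two classes of an inseparable labelling, which is the property of uncountable parts of a Luzin family used in \cite{bice-koszmider}. We get the stronger property from Bernstein's classical argument.

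\begin{proposition}\label{inseparable}
For every nonempty countable $\Lambda$, there is an almost disjoint family with an inseparable labelling by $\Lambda$.
\end{proposition}

\begin{proof}
Identify $\N$ with the set of finite binary sequences. For $x\in2^\N$ let $D_x$ be the set of initial segments of $x$. These sets are almost disjoint and $x\mapsto D_x$ is continuous. Enumerate in type $2^{\aleph_0}$ the pairs $(C,\lambda)$, where $C\subseteq2^\N$ is uncountable and closed and $\lambda\in\Lambda$. For each pair in turn, pick $x\in C$ not picked before and give $D_x$ the label $\lambda$. Label the remaining sets arbitrarily.

If $\mathcal F_\lambda$ is as in the definition, then $\{x:D_x\notin\mathcal F_\lambda\}$ is a $G_\delta$ set with only countably many points labelled $\lambda$. Deleting them leaves a $G_\delta$ set with no uncountable closed subset, and such a set is countable. Hence all but countably many $D_x$ lie in every $\mathcal F_\lambda$.
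\end{proof}

\section{A Commutative Akemann-Doner Construction}

For a scalar $k$-linear form $\varphi$ on an algebra, put
\[d'\varphi(a_1,\dots,a_{k+1})=\sum_{i=1}^k(-1)^i\varphi(a_1,\dots,a_ia_{i+1},\dots,a_{k+1}).\]
The pullback $\lambda^*$ along a homomorphism $\lambda$ commutes with $d'$. We write $\delta_x$ for evaluation at $x$ and $e_x$ for the indicator of $\{x\}$. The labels are supplied by a dimension count.

\begin{lemma}\label{labels}
For every $k\geq2$ there are a finite set $X_k$, a finite set $\Lambda_k$ of injective $*$-homomorphisms $\C^2\to\C^{X_k}$, a $k$-linear form $\psi_k$ on $\C^{X_k}$ and $\epsilon_k>0$ such that
\begin{enumerate}
\item $\lambda^*d'\psi_k=0$ for all $\lambda\in\Lambda_k$,
\item $\max_{\lambda\in\Lambda_k}\|\lambda^*(\psi_k-d'\chi)\|>\epsilon_k$ for all $(k-1)$-linear forms $\chi$ on $\C^{X_k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a prime $q>(2k)^{k-1}$ and let $X_k=\{0,\dots,2k-1\}\times\mathbb F_q$. For each of the $q^k$ polynomials $f$ over $\mathbb F_q$ of degree less than $k$, let $\lambda_f(e_1)$ and $\lambda_f(e_2)$ be the indicators of the graph of $f$ over $\{0,\dots,k-1\}$ and over $\{k,\dots,2k-1\}$ respectively. Let $\Lambda_k$ consist of the $\lambda_f$.

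Given $f$ and $w\in\{1,2\}^k$, choose distinct $x_1,\dots,x_k$ with $x_j$ in the support of $\lambda_f(e_{w_j})$. These $k$ points determine $f$. So $\delta_{x_1}\otimes\dots\otimes\delta_{x_k}$ pulls back to $\delta_{w_1}\otimes\dots\otimes\delta_{w_k}$ along $\lambda_f$ and to $0$ along every other member of $\Lambda_k$. Thus every $\Lambda_k$-indexed tuple of $k$-linear forms on $\C^2$ equals $(\lambda^*\psi)_\lambda$ for some $\psi$.

Let $\omega=d'(\delta_1\otimes\delta_2\otimes\delta_1\otimes\cdots)$, with $k-1$ alternating factors. Then $d'\omega=0$ and $\omega(e_1,e_1,e_2,e_1,\dots)=-1$. The tuples $(t_\lambda\omega)_\lambda$ with $t_\lambda\in\C$ form a space of dimension $q^k$. The tuples $(\lambda^*d'\chi)_\lambda$ form a space of dimension at most $(2kq)^{k-1}<q^k$. Choose $\psi_k$ so that $(\lambda^*\psi_k)_\lambda$ is in the first space but not in the second, and let $\epsilon_k$ be half its distance from the second.
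\end{proof}

We fix the following objects for the rest of the section.

\begin{definition}\label{construction} $ $
\begin{itemize}
\item $X$ and $\Lambda$ are the disjoint unions of the $X_k$ and of the $\Lambda_k$, for $k\geq2$. Each $\C^{X_k}$ is regarded as an ideal of $\ell_\infty(X)$.
\item $\LL$ is an almost disjoint family with an inseparable labelling $(\lambda_D)_{D\in\LL}$ by $\Lambda$, as given by Proposition \ref{inseparable}.
\item For $D\subseteq\N$, the homomorphism $P_D:\ell_\infty(X)\to\ell_\infty(\N\times X)$ is defined by $(P_Dv)(s,x)=1_D(s)v(x)$.
\item $I$ is the closed linear span of $c_0(\N\times X)$ and the algebras $P_D\lambda_D(\C^2)$, for $D\in\LL$. It is a $C^*$-algebra, and $\Omega$ is its spectrum.
\item $K$ is the one-point compactification of the disjoint union of $\Omega$ and a discrete set $\{t_s:s\in\N\}$.
\end{itemize}
\end{definition}

The supports of the projections $P_D\lambda_D(e_i)$ are almost disjoint. Hence $\Omega$ consists of the isolated points $\N\times X$ and one limit point for each $(D,i)\in\LL\times\{1,2\}$. In particular $K$ is separable, its third derived set is empty, $I^*=\ell_1(\Omega)$, and each element of $I$ vanishes off a countable subset of $\Omega$.

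Call a multilinear form \emph{finitely supported} if it is a linear combination of products of point evaluations. The next lemma is a case of well known results on weakly continuous multilinear maps (see \cite{ahv}).

\begin{lemma}\label{approximation}
Every bounded multilinear form on $I$ is a norm limit of finitely supported forms.
\end{lemma}

\begin{proof}
By a diagonal argument, every bounded sequence in $I$ has a subsequence which converges pointwise on $\Omega$ and so is weakly Cauchy. We prove by induction on $j$ both the lemma for $j$-linear forms $\chi$ and the assertion that $\chi(a^1_p,\dots,a^j_p)$ converges whenever all the sequences $(a^i_p)_p$ are weakly Cauchy. The case $j=1$ is clear.

For $j>1$, define $T:I^{j-1}\to\ell_1(\Omega)$ by $T(a^2,\dots,a^j)=\chi(\,\cdot\,,a^2,\dots,a^j)$. Composing $T$ with functionals and using the inductive hypothesis, we see that $T(a^2_p,\dots,a^j_p)$ is weakly Cauchy. By Schur's theorem it converges in norm. This gives the assertion, and also shows that $T$ maps the product of the unit balls to a relatively compact subset of $\ell_1(\Omega)$. Therefore $\chi$ is a norm limit of finite sums $\sum_x\delta_x\otimes\chi_x$, where $\chi_x$ is the $x$-th coordinate of $T$. Now apply the inductive hypothesis to each $\chi_x$.
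\end{proof}

\begin{theorem}\label{main}
For the space $K$ of Definition \ref{construction}, $H^n(C(K),C(K))\neq0$ for all $n\geq3$.
\end{theorem}

\begin{proof}
Let $k=n-1$. For $s\in\N$, let $\varphi_s$ be the pullback of $\psi_k$ along the homomorphism $\ell_\infty(\N\times X)\to\C^{X_k}$, $a\mapsto a(s,\cdot)|_{X_k}$. We claim that
\begin{equation}\label{asymptotic}
\lim_{s\to\infty}d'\varphi_s(a_1,\dots,a_{k+1})=0\qquad(a_1,\dots,a_{k+1}\in I).
\end{equation}
The forms are uniformly bounded, so we may assume that each $a_i$ either has finite support or lies in some $P_{D_i}\lambda_{D_i}(\C^2)$. If some $a_i$ has finite support, or two of the $D_i$ differ, then for every large $s$ one of the $a_i(s,\cdot)$ is zero. If all $D_i$ equal $D$, the expression vanishes for all $s$, by Lemma \ref{labels}(1) if $\lambda_D\in\Lambda_k$ and trivially otherwise. This proves \eqref{asymptotic}.

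Let $A=C(K)=\C1\oplus I\oplus c_0$, where $c_0$ is the ideal of functions vanishing off $\{t_s:s\in\N\}$. Write $\dot a$ for the component of $a$ in $I$. Evaluation at the points $t_s$ makes $\ell_\infty$ a symmetric $A$-module containing this ideal. Define $\Psi:A^k\to\ell_\infty$ by
\[\Psi(a_1,\dots,a_k)(s)=\varphi_s(\dot a_1,\dots,\dot a_k).\]
As $\Psi$ vanishes when one of its arguments is $1$, so does $d\Psi$. If all arguments are in $I\oplus c_0$, then the first and last terms of $d\Psi$ lie in $c_0$. So does the sum of the other terms, by \eqref{asymptotic}, because $a\mapsto\dot a$ is multiplicative on $I\oplus c_0$. Thus $d\Psi$ is an $n$-cocycle with values in $c_0\subseteq A$.

Suppose that $d\Psi=d\theta$ for a bounded $k$-linear $\theta:A^k\to A$. Let $\theta_s$ and $\theta_\infty$ be the forms on $I$ obtained by evaluating $\theta$ at $t_s$ and at $\infty$. Elements of $I$ vanish at these points, so $d'\theta_s=d'\varphi_s$ and $d'\theta_\infty=0$ on $I$. Hence $\xi_s=\varphi_s-\theta_s+\theta_\infty$ satisfies $d'\xi_s=0$. Put
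\[\chi_s(a_1,\dots,a_{k-1})=-\lim_u\xi_s(u,a_1,\dots,a_{k-1}),\]
where $u$ runs through an approximate unit of $I$ along an ultrafilter refining the order filter. The identity $d'\xi_s(u,a_1,\dots,a_k)=0$ gives $\xi_s=d'\chi_s$. Since $t_s\to\infty$, we have $\theta_s\to\theta_\infty$ pointwise, and so
\begin{equation}\label{recovered}
\varphi_s-d'\chi_s\to0\quad\text{pointwise on }I^k.
\end{equation}

By Lemma \ref{approximation}, we can make each $\chi_s$ finitely supported while keeping \eqref{recovered}. Delete from $\chi_s$ all terms involving a non-isolated point of $\Omega$. What remains is a finitely supported form $\chi'_s$ defined on all of $\ell_\infty(\N\times X)$. Only countably many points are involved, so for all but countably many $D\in\LL$ the forms $\chi_s$ and $\chi'_s$ agree on $P_D\lambda_D(\C^2)$ for every $s$. For $\lambda\in\Lambda_k$, let
\[\mathcal F_\lambda=\{D\subseteq\N:\|\lambda^*P_D^*(\varphi_s-d'\chi'_s)\|\leq\epsilon_k\text{ for all but finitely many }s\}.\]
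For fixed $s$ the inequality depends on only finitely many coordinates of $D$, so $\mathcal F_\lambda$ is $F_\sigma$. Pointwise convergence of forms on $\C^2$ is norm convergence, so by \eqref{recovered} the set $\mathcal F_\lambda$ contains all but countably many $D\in\LL$ labelled $\lambda$.

Inseparability now yields an infinite $D\in\bigcap_{\lambda\in\Lambda_k}\mathcal F_\lambda$. For $s\in D$ we have $P_D^*\varphi_s=\psi_k$ on $\C^{X_k}$. So for large $s\in D$ the restriction of $P_D^*\chi'_s$ to $\C^{X_k}$ contradicts Lemma \ref{labels}(2).
\end{proof}

\section{The Helemskii Construction}

Helemskii splits the multiplication of an ideal of $C(K)$ by means of a partition of unity on its spectrum. A metric lets us do this for all maximal ideals at once, continuously in the point.

\begin{theorem}\label{metrizable}
If $K$ is compact and metrizable, then $H^n(C(K),C(K))=0$ for all $n\geq1$.
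\end{theorem}

\begin{proof}
By Kamowitz's theorem we may assume $n\geq2$. Fix a compatible metric $\rho\leq1$. Choose continuous $g_j:[0,1]\to[0,1]$, for $j\geq0$, such that $g_j$ vanishes outside $(2^{-j-1},2^{-j+1})$ and $\sum_jg_j^2=1$ on $(0,1]$. Put $g_{j,x}=g_j(\rho(x,\cdot))$. Given an $n$-cocycle $\varphi$, define
\[\chi_j(a_1,\dots,a_{n-1})(x)=\varphi\big(g_{j,x},\,g_{j,x}(a_1-a_1(x)),\,a_2,\dots,a_{n-1}\big)(x).\]
This is continuous in $x$, because $x\mapsto g_{j,x}$ is norm continuous.

For a finite set $J$ of indices, $\sum_{j\in J}\chi_j(a_1,\dots,a_{n-1})(x)$ is the average of the same expression with $g_{j,x}$ replaced in both places by $\sum_{j\in J}\zeta_jg_{j,x}$, over all signs $\zeta_j=\pm1$. At most two of the $g_j$ are nonzero at any point, so these functions have norm at most $\sqrt2$. Therefore
\[\Big\|\sum_{j\in J}\chi_j(a_1,\dots,a_{n-1})\Big\|\leq2\|\varphi\|\sup_{\rho(x,y)\leq2^{1-\min J}}|a_1(y)-a_1(x)|\prod_{i=2}^{n-1}\|a_i\|.\]
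As $a_1$ is uniformly continuous, $\sum_j\chi_j(a_1,\dots,a_{n-1})$ converges in $C(K)$ and defines a bounded cochain $\chi$.

Evaluate $d\varphi(g_{j,x},g_{j,x}(a_1-a_1(x)),a_2,\dots,a_n)=0$ at $x$. Using $g_{j,x}(x)=0$ and
\[(a_1-a_1(x))a_2=\big(a_1a_2-(a_1a_2)(x)\big)-a_1(x)\big(a_2-a_2(x)\big),\]
we obtain
\[d\chi_j(a_1,\dots,a_n)(x)=-\varphi\big(g_{j,x}^2(a_1-a_1(x)),a_2,\dots,a_n\big)(x).\]
The series $\sum_jg_{j,x}^2(a_1-a_1(x))$ converges in norm to $a_1-a_1(x)$, so
\[d\chi(a_1,\dots,a_n)=-\varphi(a_1,\dots,a_n)+a_1\varphi(1,a_2,\dots,a_n).\]
Finally let $\theta(a_1,\dots,a_{n-1})=a_1\varphi(1,1,a_2,\dots,a_{n-1})$. From $d\varphi(1,1,a_2,\dots,a_n)=0$ we get $d\theta(a_1,\dots,a_n)=a_1\varphi(1,a_2,\dots,a_n)$. Hence $\varphi=d(\theta-\chi)$.
\end{proof}

\section{The Hochschild-Kostant-Rosenberg Construction}

In this section $K$ is an uncountable compact metric space, $A=C(K)$, and tensor products of Banach spaces are completed in the projective norm. The antisymmetric cycles of \cite{hkr} are boundaries over $A$. We will show that their primitives cannot be chosen in a bounded multilinear way.

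\begin{definition} $ $
\begin{itemize}
\item $C_m=A^{\otimes(m+1)}$, with factors numbered $0,\dots,m$. For $i<m$, the face $\partial_i:C_m\to C_{m-1}$ multiplies the factors $i$ and $i+1$, while $\partial_m$ multiplies the factor $m$ into the factor $0$. We put $\partial=\sum_i(-1)^i\partial_i$.
\item $q_i:\{0,\dots,m\}\to\{0,\dots,m-1\}$ records where $\partial_i$ sends each factor. It also denotes the homomorphism $\Z^{m+1}\to\Z^m$ given on the standard bases by $\mathbf e_j\mapsto\mathbf e_{q_i(j)}$.
\item $U$ is the unit ball of $L_\infty(\T)$ with the weak$^*$ topology, $z$ is the coordinate function on $\T$, and $\UU$ is a free ultrafilter on $\N$.
\item $W_m$ is the space of functions on $\Z^{m+1}$ of the form
\[F(\mathbf n)=\int_{U^{m+1}}\hat u_0(n_0)\cdots\hat u_m(n_m)\,d\nu(u),\]
where $\nu$ is a complex Borel measure. The norm of $F$ is the infimum of $\|\nu\|$.
\end{itemize}
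\end{definition}

The integrands are continuous, so closed balls of $W_m$ are closed under pointwise limits along ultrafilters. Translations of $\Z^{m+1}$ act isometrically on $W_m$. If $\alpha\neq\beta$ and each of the coordinates $n_\alpha$, $n_\beta$ is injective on $S\subseteq\Z^{m+1}$, then the Cauchy-Schwarz and Bessel inequalities give
\begin{equation}\label{bessel}
\sum_{\mathbf n\in S}|F(\mathbf n)|\leq\|F\|.
\end{equation}
This applies to the fibres of $q_i$, so we can define
\[\partial_iF(\mathbf n)=\sum_{q_i(\mathbf n')=\mathbf n}F(\mathbf n'),\qquad\partial=\sum_i(-1)^i\partial_i.\]
By Fubini's theorem, $\partial_iF$ is represented by the image of $\nu$ under the Borel map multiplying the two relevant coordinates. So $\partial_i:W_m\to W_{m-1}$ is a contraction. The number $\tr F=\int(\int_\T u_0\cdots u_m)\,d\nu$ equals $(\partial_0^mF)(0)$, so it does not depend on $\nu$. Moreover $\tr\partial_iF=\tr F$ for every $i$.

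For a bounded linear $\tau:C(\T)\to W_m$ and $0\leq j\leq m$, define $c_j\tau\in W_m$ by
\[c_j\tau(\mathbf n)=\lim_{k\to\UU}\tau(z^k)(\mathbf n+k\mathbf e_j).\]
Then $\|c_j\tau\|\leq\|\tau\|$. The next lemma says that a high frequency cannot be shared between two factors.

\begin{lemma}\label{leibniz}
For all $i$ and $l$ we have $c_l(\partial_i\tau)=\sum_{q_i(j)=l}\partial_i(c_j\tau)$.
\end{lemma}

\begin{proof}
Let $\alpha,\beta$ be the two indices identified by $q_i$, and let $\eta>0$. We claim that there is $N$ such that, for every fibre $\ell$ of $q_i$ and all $\|a\|\leq1$,
\begin{equation}\label{tail}
\sum\{|\tau(a)(\mathbf n)|:\mathbf n\in\ell,\ |n_\alpha|>N,\ |n_\beta|>N\}\leq\eta.
\end{equation}
If not, we can recursively choose $a_p$ in the unit ball and finite subsets $S_p$ of fibres such that $\sum_{S_p}|\tau(a_p)(\mathbf n)|>\eta$, and such that $|n_\alpha|$ and $|n_\beta|$ on $S_p$ exceed all their values on the earlier sets. With suitable unimodular $\zeta_{\mathbf n}$, the functionals $\mu_p(a)=\sum_{S_p}\zeta_{\mathbf n}\tau(a)(\mathbf n)$ have norm greater than $\eta$. By \eqref{bessel} applied to $\bigcup_pS_p$, all finite sums $\sum\pm\mu_p$ have norm at most $\|\tau\|$. But $C(\T)^*$ is an $L_1$-space and so has cotype $2$, which forces $\sum\|\mu_p\|^2<\infty$. This contradiction proves the claim.

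Fix $\mathbf n\in\Z^m$. Let $S$ be any finite subset of $q_i^{-1}(\mathbf n)$ containing the finitely many points $\mathbf n'$ of this fibre with $\min(|n'_\alpha|,|n'_\beta|)\leq N$. For large $k$, the one or two sets $S+k\mathbf e_j$ with $q_i(j)=l$ are disjoint subsets of $q_i^{-1}(\mathbf n+k\mathbf e_l)$. They contain every point of that fibre which is not counted in \eqref{tail}. Taking the limit in $k$ gives
\[\Big|c_l(\partial_i\tau)(\mathbf n)-\sum_{q_i(j)=l}\ \sum_{\mathbf n'\in S}c_j\tau(\mathbf n')\Big|\leq\eta.\]
Now let $S$ exhaust the fibre, using \eqref{bessel}, and then let $\eta\to0$.
\end{proof}

The space $K$ contains a copy of $2^\N$. Extending the binary expansion map, we get a continuous surjection $K\to[0,1]$, and hence one onto $\T$, with a Borel right inverse. These maps induce unital $*$-homomorphisms $h:C(\T)\to A$ and $\kappa:A\to L_\infty(\T)$ such that $\kappa h$ is the inclusion. We also write $\kappa$ for the contraction $C_m\to W_m$ given by
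\[\kappa(a_0\otimes\dots\otimes a_m)(\mathbf n)=\prod_j\widehat{\kappa a_j}(n_j).\]
It commutes with all faces.

\begin{proposition}\label{no-splitting}
For $m\geq2$, there is no bounded linear $R:C_m\to W_m$ with $R\partial=0$ and $\partial R=\kappa\partial$.
\end{proposition}

\begin{proof}
Since $A$ is amenable, $H^n(A,A^*)=0$ for all $n\geq1$ (see \cite{johnson}). These are the cohomology groups of the dual of the complex $(C_n,\partial)$, so by the closed range theorem that complex is exact in positive degrees. Let $r=m-1$ and let $Z$ be the kernel of $\partial$ on $C_r$. If $R$ exists, exactness and the open mapping theorem give a bounded $\sigma:Z\to W_m$ with $R=\sigma\partial$, and then $\partial\sigma=\kappa$ on $Z$. Put
\[\gamma(a_1,\dots,a_r)=\sum_{\pi}\operatorname{sgn}(\pi)\,1\otimes ha_{\pi(1)}\otimes\dots\otimes ha_{\pi(r)}\qquad(a_t\in C(\T)),\]
where $\pi$ ranges over the permutations of $\{1,\dots,r\}$. This lies in $Z$, as the inner faces vanish and the first and last cancel. So $\tau=\sigma\gamma$ is a bounded $r$-linear map into $W_{r+1}$ with $\partial\tau=\kappa\gamma$.

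For $f:\{1,\dots,r\}\to\{0,\dots,r+1\}$ let
\[c_f\tau(\mathbf n)=\lim_{k_1\to\UU}\cdots\lim_{k_r\to\UU}\tau(z^{k_1},\dots,z^{k_r})\Big(\mathbf n+\sum_tk_t\mathbf e_{f(t)}\Big),\]
and use the same notation for maps into $W_r$. Each limit leaves a bounded multilinear map of the remaining variables. So $r$ applications of Lemma \ref{leibniz} give
\[c_g(\partial_i\tau)=\sum_{q_i\circ f=g}\partial_i(c_f\tau).\]
Take for $g$ the inclusion of $\{1,\dots,r\}$ in $\{0,\dots,r\}$. Only the identity permutation contributes to $c_g(\kappa\gamma)$, which is therefore the indicator of $0\in\Z^{r+1}$. Hence $\tr c_g(\kappa\gamma)=1$.

For $1\leq s\leq r+1$, let $f_s$ be the increasing map from $\{1,\dots,r\}$ onto $\{1,\dots,r+1\}\setminus\{s\}$, and let $b_s=\tr c_{f_s}\tau$. The solutions of $q_i\circ f=g$ are $f_1$ for $i=0$, the two maps $f_i$ and $f_{i+1}$ for $1\leq i\leq r$, and $f_{r+1}$ for $i=r+1$. We reach the contradiction
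\[1=\tr c_g(\partial\tau)=b_1+\sum_{i=1}^r(-1)^i(b_i+b_{i+1})+(-1)^{r+1}b_{r+1}=0.\qedhere\]
\end{proof}

\begin{theorem}\label{symmetric}
For every uncountable compact metric space $K$ and every $n\geq3$, there is a separable symmetric Banach module $M$ with $H^n(C(K),M)\neq0$.
\end{theorem}

\begin{proof}
Let $A$ act on the factor $0$ of each $C_j$, so that $\partial$ is a module map. Put $m=n-1$ and let $M$ be the kernel of $\partial$ on $C_m$. The $j$-cochains with values in $M$ correspond to the bounded module maps $C_j\to M$, and $d$ corresponds to composition with $\partial$. Thus $\partial:C_{m+1}\to M$ is an $n$-cocycle. If it were equal to $Q\partial$ for a bounded $Q:C_m\to M$, then $R=\kappa(1-Q)$ would contradict Proposition \ref{no-splitting}.
\end{proof}

To pass to one-sided modules we use Phillips's lemma, as Helemskii did for his lower bound. It states that $\sum_j|\mu_p(e_j)|\to0$ for every weak$^*$ null sequence $(\mu_p)$ in $\ell_\infty^*$ (see \cite{diestel}).

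\begin{theorem}\label{global}
For every uncountable compact metric space $K$ and every $n\geq3$, there is a left Banach $C(K)$-module $F$ with $\operatorname{Ext}^n(\ell_\infty(K),F)\neq0$. In particular, $C(K)$ has infinite global dimension.
\end{theorem}

\begin{proof}
Let $E=\ell_\infty(K)$ with the pointwise action. The groups $\operatorname{Ext}^n(E,F)$ are computed by module maps from the bar resolution $B_j=A\otimes A^{\otimes j}\otimes E$, whose differential $b$ is the alternating sum of the products of adjacent factors. Put $m=n-1$, let $F$ be the kernel of $b$ on $B_m$, and suppose that $\operatorname{Ext}^n(E,F)=0$. As in the previous proof, we get a bounded module map $P=1-Q:B_m\to B_m$ with $Pb=0$ and $bP=b$. We will use it to contradict Proposition \ref{no-splitting}.

We first localize $P$. Let $Y=A^{\otimes m}$. Regard elements $w$ of $C_j$ or of $E\otimes A^{\otimes j}$ as functions $x\mapsto w(x)\in A^{\otimes j}$ on $K$, by evaluating the first factor. These functions have relatively compact range. Put $\partial^xy=(\partial(1\otimes y))(x)$, so that $(\partial w)(x)=\partial^xw(x)$ for $w\in C_j$. Let $\Delta:B_j\to E\otimes A^{\otimes j}$ be the contraction $a\otimes y\otimes e\mapsto ae\otimes y$, and define $P_x:Y\to Y$ by
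\[P_xy=\big(\Delta P(1\otimes y\otimes e_x)\big)(x).\]
We have $(\Delta bw)(x)=\partial^x(\Delta w)(x)$ for $w\in B_j$. Also, for $y=a\otimes y'\in A^{\otimes(m+1)}$,
\[b(1\otimes y\otimes e_x)=1\otimes\partial^xy\otimes e_x+(a-a(x))\otimes y'\otimes e_x,\]
and $w\mapsto(\Delta Pw)(x)$ kills the last term because $P$ is a module map. Hence
\begin{equation}\label{local}
\partial^xP_x=\partial^x\qquad\text{and}\qquad P_x\partial^x=0.
\end{equation}
For $w\in C_m$ put $v_w(x)=P_xw(x)$. For every finite $S\subseteq K$,
\begin{equation}\label{samples}
\Big\|\sum_{x\in S}e_x\otimes v_w(x)\Big\|_{E\otimes Y}\leq\|P\|\,\|w\|.
\end{equation}
Indeed, it suffices to consider $w=a\otimes y$, and then the sum is the average of $\zeta\cdot\Delta P(a\otimes y\otimes\zeta)$ over all $\zeta=\sum_{x\in S}\pm e_x$.

Next we show that $v_w$ has relatively compact range. It suffices to show this for the bounded function $x\mapsto P_xy$, where $y\in Y$ is fixed. Take increasing finite dimensional subspaces $Y_p$ with dense union in $Y$. If the range is not relatively compact, there are $\eta>0$, points $x_p$ and norm one functionals $\phi_p$ vanishing on $Y_p$ such that $|\phi_p(P_{x_p}y)|>\eta$. The $\phi_p$ tend to $0$ uniformly on compact sets, so
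\[\mu_p(e)=\phi_p\big((\Delta P(1\otimes y\otimes e))(x_p)\big)\to0\qquad(e\in E).\]
Since $|\mu_p(e_{x_p})|>\eta$, this contradicts Phillips's lemma.

It remains to map $v_w$ into $W_m$. Let $\Gamma_j$ be the space of functions $K\to A^{\otimes j}$ with relatively compact range, with the supremum norm. The functions with finite range are dense in it, and so is the span of the elementary functions $e\otimes a_1\otimes\dots\otimes a_j$ with $e\in E$. The formula $(\partial_iv)(x)=(\partial_i(1\otimes v(x)))(x)$ defines contractions $\Gamma_j\to\Gamma_{j-1}$, which act on elementary functions by multiplying the usual factors. The spectrum of $L_\infty(\T)$ is extremally disconnected, hence projective by \cite{gleason}, so $\kappa:A\to L_\infty(\T)$ extends to a $*$-homomorphism $\Theta:E\to L_\infty(\T)$. Any bilinear form $L$ on $E\times A^{\otimes j}$ with
\begin{equation}\label{domination}
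|L(e,y)|\leq\|\Theta e\|_{L_1}\|y\|
\end{equation}
defines a functional of norm at most $1$ on $\Gamma_j$, as one checks on functions with finite range. In particular,
\[\hat v(\mathbf n)=\widehat{\Theta e}(n_0)\prod_{t=1}^j\widehat{\kappa a_t}(n_t)\qquad(v=e\otimes a_1\otimes\dots\otimes a_j)\]
extends continuously to all $v\in\Gamma_j$, and $\hat w=\kappa w$ for $w\in C_j$.

Put $Rw=\hat v_w$. The function $v_w$ is a uniform limit of functions $\sum_t1_{K_t}\otimes v_w(x_t)$, where $(K_t)$ is a finite partition of $K$ and $x_t\in K_t$. Applying the contraction $e\mapsto\sum_te(x_t)1_{K_t}$ to \eqref{samples}, we see that these have norm at most $\|P\|\|w\|$ in $E\otimes Y$. Their transforms obey the same bound in $W_m$ and converge pointwise to $Rw$. So $R:C_m\to W_m$ is bounded, and $R\partial=0$ by \eqref{local}.

Finally, fix $i$ and $\mathbf n\in\Z^m$, and let $\beta\neq0$ be one of the two indices identified by $q_i$. For $v\in\Gamma_m$ consider the finite sums
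\[L_N(v)=\sum_{q_i(\mathbf n')=\mathbf n}\max\big(0,1-|n'_\beta|/N\big)\,\hat v(\mathbf n').\]
For elementary $v$, this is the expression for $\widehat{\partial_iv}(\mathbf n)$ with $\kappa a_\beta$ replaced by its Fej\'er mean. Thus each $L_N$ satisfies \eqref{domination}, and $L_N(v)\to\widehat{\partial_iv}(\mathbf n)$ for elementary $v$, hence for all $v\in\Gamma_m$. On the other hand $L_N(v_w)\to(\partial_iRw)(\mathbf n)$ by \eqref{bessel}. Therefore $\partial Rw=\widehat{\partial v_w}$. By \eqref{local} we have $\partial v_w=\partial w$, so $\partial R=\kappa\partial$. This contradicts Proposition \ref{no-splitting}.
\end{proof}

\end{document}
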